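# PSPACE-Hardness of Approximating Deterministic, Randomized and Quantum Query Complexity

Claude

*Autonomous unpublished manuscript*

## Abstract

Given a circuit for a Boolean function on $n$ variables, we study how hard it is to estimate the number of input bits that must be read to evaluate the function. Loff and Milovanov proved that computing the deterministic query complexity exactly is PSPACE-complete. It remained open whether this hardness survives a multiplicative error.

We prove that approximation within a factor $n^{1/2-\varepsilon}$ is PSPACE-hard for every fixed $\varepsilon>0$, under deterministic polynomial-time reductions. The exponent is optimal unless PSPACE equals the polynomial hierarchy. The same reduction gives the factor $n^{1/2-\varepsilon}$ for zero-error and bounded-error randomized query complexity, and $n^{1/4-\varepsilon}$ for quantum query complexity. For functions with a promise, the factor for the classical measures is $n^{1-\varepsilon}$.

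The main ingredient is an interactive proof for PSPACE with an additional property. In every accepted transcript for a false statement, all but a few of the verifier's challenges can be predicted, up to a short list, from the preceding messages.

## 1 Introduction

A query algorithm knows a function $f:\{0,1\}^n\to\{0,1\}$ and must evaluate it on an unknown input. It pays for each input bit that it reads and for nothing else. Let $\mathrm D(f)$ be the least worst-case cost of a deterministic algorithm. Let $\mathrm R_0(f)$, $\mathrm R(f)$ and $\mathrm Q(f)$ be the zero-error randomized, bounded-error randomized and bounded-error quantum costs.

We study estimators that receive a circuit for $f$. An estimator has *factor* $\rho$ if its output lies between the true cost and $\rho$ times that cost. Any such estimator decides whether the circuit is constant, so estimation is NP-hard for every factor. The question is where estimation lies between NP and PSPACE.

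Loff and Milovanov [16] showed that computing $\mathrm D(f)$ exactly is PSPACE-complete. Their reduction gives an additive gap and leaves multiplicative approximation open. We determine the exponent of the factor up to which PSPACE-hardness persists.

**Obstacles to a large gap.** A decision tree plays a game against an adversary who answers its queries, so one would like to encode a quantified formula in this game. However, the function sees only the final input and cannot enforce the order of the moves. In addition, every total function has an input whose shortest certificate has length at least $\sqrt{\mathrm D(f)}$. Certificate length can be computed in the polynomial hierarchy, which limits the possible gap.

Randomized and quantum algorithms raise a further difficulty. Against them, the adversary must choose the whole input in advance. That input has polynomial length, so it has no room for a general winning strategy.

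**Predictable challenges.** Our inputs hold transcripts of an interactive proof. Each challenge of the verifier determines the address at which one piece of the transcript is stored. For a true formula, the challenges can be random, and the pieces are hard to find. For a false formula, a transcript is accepted only if almost every challenge is a root of a polynomial that the query algorithm can compute. The algorithm then knows where to look.

### 1.1 Results

The table lists the factors within which we prove approximation PSPACE-hard.

| Functions | Measure | Factor | Exponent optimal? |
|---|---|---|---|
| Total | $\mathrm D,\ \mathrm R_0$ | $n^{1/2-\varepsilon}$ | Yes, unless PSPACE = PH |
| Total | $\mathrm R$ | $n^{1/2-\varepsilon}$ | Not determined |
| Total | $\mathrm Q$ | $n^{1/4-\varepsilon}$ | Not determined |
| With a promise | $\mathrm D,\ \mathrm R_0,\ \mathrm R$ | $n^{1-\varepsilon}$ | Yes |

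Below, $\Phi$ is a fully quantified Boolean formula. The running time of each reduction is a polynomial whose degree depends on $\varepsilon$.

**Theorem 1.1 (Total functions).** For every fixed $\varepsilon>0$, a deterministic polynomial-time algorithm maps $\Phi$ to a circuit for a total function $f:\{0,1\}^n\to\{0,1\}$ such that

$$
\begin{aligned}
\Phi\text{ false}&\ \Longrightarrow\ \mathrm D(f)\le n^{1/2+\varepsilon}\ \text{ and }\ \mathrm Q(f)\le n^{1/4+\varepsilon},\\
\Phi\text{ true}&\ \Longrightarrow\ \mathrm R(f)\ge n^{1-\varepsilon}\ \text{ and }\ \mathrm Q(f)\ge n^{1/2-\varepsilon}.
\end{aligned}
$$

Since $\mathrm R/3\le \mathrm R_0\le\mathrm D$ and $\mathrm R\le\mathrm D$, rescaling $\varepsilon$ gives the first three rows. The last row comes from an intermediate construction.

**Theorem 1.2 (Functions with a promise).** For every fixed $\varepsilon>0$, a deterministic polynomial-time algorithm maps $\Phi$ to circuits for the domain and the values of a partial Boolean function $G$ on $n$ variables such that

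$$
\Phi\text{ false}\ \Longrightarrow\ \mathrm D(G)\le n^{\varepsilon},
\qquad
\Phi\text{ true}\ \Longrightarrow\ \mathrm R(G)\ge n^{1-\varepsilon}.
$$

The following upper bounds are consequences of known results.

**Proposition 1.3.** Let a total function $f$ be given by a circuit.

1. In polynomial space, one can compute $\mathrm D(f)$ and approximate $\mathrm R(f)$ and $\mathrm Q(f)$ within a factor $3$.
2. In polynomial time with a $\Sigma_3^p$ oracle, one can approximate $\mathrm D(f)$ and $\mathrm R_0(f)$ within a factor $\sqrt n$.

Theorem 1.1 also yields hardness for the minimum number of leaves of a decision tree.

**Corollary 1.4 (Tree size).** For every fixed $\varepsilon>0$, it is PSPACE-hard to distinguish circuits on $n$ variables whose function has a decision tree with at most $2^{n^{1/2+\varepsilon}}$ leaves from those whose function requires at least $2^{n^{1-\varepsilon}}$ leaves.

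Theorem 1.2 is proved in Section 6, Theorem 1.1 and Corollary 1.4 in Section 7, and Proposition 1.3 in Section 8.

### 1.2 Proof dependencies

The classical hardness results use only the PSPACE-completeness of quantified 3-CNF formulas. The quantum bounds also use quantum search and the weighted adversary bound, both stated in Section 4. Proposition 1.3 uses a theorem of Gutoski and Wu and standard inequalities for certificates, stated in Section 8.

## 2 Technical overview

### 2.1 Making a false proof need luck repeatedly

The usual interactive proof for PSPACE passes a claim through $M$ levels. One lucky challenge can turn a false claim into a true one, after which the prover needs no more luck.

We run $T\gg M$ rounds and never discard a claim. In each round, all the claims at one level are combined into one new claim at the level below. Consider the lowest level that holds a false claim. Either the challenge lies in a short list, or a false claim appears at a lower level. The second alternative can occur fewer than $M$ times, however large $T$ is.

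### 2.2 Converting predictions into fewer queries

We divide a transcript into $T$ records and hide each record in its own table. The address of a record is determined by its challenge. The prover's messages are secret-shared among the earlier records, so a later record does not disclose the address of a missing one.

Together, the $T$ records reveal one further address. This lets us iterate the construction on a $T$-ary tree of constant height $h$. For a false formula, an algorithm recurses on at most $M$ children of each node and predicts the addresses of the others. For a true formula, it needs $\Omega(T^h)$ queries to learn anything substantial about the value at the root. We call this structure a *container*.

### 2.3 Removing the promise

A container can be opened quickly when the formula is false, but checking that it is well formed remains expensive. We take $N=T^h$ containers and arrange that at most one needs checking.

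The value in a container points into a directory. A container wins if that pointer leads to evidence against every other container. When containers are easy to open, a knockout tournament finds the only possible winner in about $N$ queries. When they are hard to open, a randomized algorithm needs about $N^2$ queries. The input length is also about $N^2$.

## 3 Related work

**How the function is represented.** From a full truth table, deterministic query complexity is computable in polynomial time [1], and quantum query complexity has a semidefinite characterization [6]. Loff and Milovanov [16] studied both truth tables and circuits, proving $\mathrm{NC}^1$-hardness for the former and PSPACE-completeness for the latter. Theirs is the closest earlier result. Hardness of finding small decision trees from examples, from another tree, or from queries appears in [14, 20, 15]. Those results concern tree size or average depth and give hardness at the level of NP.

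**Sources of the techniques.** Section 5 uses the arithmetization behind IP = PSPACE [17, 18] in Shen's form [19]. Combining claims along a curve is standard; see, for example, Feige and Kilian [11]. Tracking the challenges that rescue a false claim is the viewpoint of round-by-round soundness [10]. We retain old claims in order to force such challenges in almost every round.

The directory in Section 7 adapts the pointer functions of Göös, Pitassi and Watson [12], with the balanced pointer trees of Ambainis et al. [5]. Placing information at an address that is hard to compute is also the idea behind cheat sheets [3]. The quantum tournament search goes back to Sun, Yao and Zhang [21]. Ben-David and Kothari [7] recently used a tournament followed by a single verification in a similar way.

## 4 Preliminaries

### 4.1 Queries and probes

Bounded-error algorithms err with probability at most $1/3$ on every input in the domain. The measure $\mathrm R_0$ is the worst-case expected cost of an algorithm that never errs. Logarithms are binary.

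Our inputs are divided into *slots*, each with a distinguished *flag* bit. A *probe* reads one whole slot. A lower bound on probes is therefore also a lower bound on bit queries. We assume that classical algorithms never repeat a probe.

**Lemma 4.1 (Blind probes).** Run a deterministic algorithm on a random input in which a certain table of $s$ slots has exactly one flagged slot. Suppose that a rule depending only on the preceding history declares some probes to this table *blind*. Suppose also that, before each blind probe, the flagged slot is conditionally uniform among the unprobed slots. If $q$ is the number of probes to the table, then

$$\Pr[\text{a blind probe finds the flag}]\le 4\,\mathbb E[q]/s.$$

*Proof.* A blind probe made when fewer than $s/2$ slots have been probed succeeds with conditional probability at most $2/s$. These probes contribute at most $2\mathbb E[q]/s$. Any other probe requires $q>s/2$, which has probability at most $2\mathbb E[q]/s$. ∎

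### 4.2 Quantum tools

**Quantum search [8].** Given a predicate on $s$ items, a quantum algorithm returns a uniformly random satisfying item, or reports that none exists, using $O(\sqrt s\log(1/\delta))$ evaluations and failing with probability at most $\delta$. A predicate computed with bounded error can be used after amplification, at a further logarithmic cost.

**Weighted adversary bound ([4], in the form of [2]).** Let $(X,Y)$ be a random pair with $f(X)=0$ and $f(Y)=1$. For a bit position $b$, put

$$\theta_0(x,b)=\Pr[X_b\ne Y_b\mid X=x],\qquad \theta_1(y,b)=\Pr[X_b\ne Y_b\mid Y=y].$$

Suppose that $\theta_0(x,b)\theta_1(y,b)\le\eta$ whenever $(x,y)$ has positive probability and $x_b\ne y_b$. Then $\mathrm Q(f)=\Omega(\eta^{-1/2})$.

It suffices to verify this condition with slots in place of bits, since a slot differs whenever one of its bits does.

### 4.3 Parameters

Let $\Phi$ be a prenex formula on $\nu$ variables whose matrix is a 3-CNF with at most $\nu$ clauses. By adding dummy variables, we may assume that $\nu$ exceeds any constant depending on $\varepsilon$. Fix an integer $h>\max\{2,7/\varepsilon\}$ and put

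$$
M=\nu(\nu+1),\qquad T=2^{\lceil h\log M\rceil},\qquad N=T^h,\qquad \lambda=2\log N.
$$

Let $\mathbb F$ be the field with $N^2$ elements, identified with $\{0,1\}^\lambda$. Its size is polynomial in $\nu$, so a representation can be found by exhaustive search. Constants in asymptotic notation may depend on $h$.

## 5 An interactive proof with predictable challenges

A *transcript* is a sequence $(\Pi_1,r_1,\ldots,\Pi_{T-1},r_{T-1})$ of messages $\Pi_t$ and challenges $r_t\in\mathbb F$.

**Theorem 5.1.** There is a polynomial-time acceptance test for transcripts, with messages of a fixed length $O(T^2\log T)$, that has the following properties.

1. If $\Phi$ is true, there are functions $\Pi_t^*(r_1,\ldots,r_{t-1})$ whose values, used as messages, make every challenge sequence accepted.
2. If $\Phi$ is false, every prefix $(\Pi_1,r_1,\ldots,r_{t-1},\Pi_t)$ determines a set $L_t\subseteq\mathbb F$ with $|L_t|\le8\nu T$. In every accepted transcript, $r_t\notin L_t$ for at most $M-1$ values of $t$.

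Neither $\Pi_t^*$ nor $L_t$ needs to be efficiently computable. The reduction uses only the acceptance test.

*Proof.*

**Polynomials.** For a polynomial $g$ in $x_1,\ldots,x_\nu$, write $g_{j,b}$ for its restriction to $x_j=b$. The universal, existential and linearization operators for $x_j$ send $g$, respectively, to

$$
g_{j,0}\,g_{j,1},\qquad 1-(1-g_{j,0})(1-g_{j,1}),\qquad (1-x_j)g_{j,0}+x_jg_{j,1}.
$$

Let $g_0$ be the product of the polynomials of degree at most three that represent the clauses. For $j=\nu,\ldots,1$, linearize each of the $\nu$ variables and then apply the operator for the quantifier of $x_j$. This produces $g_0,g_1,\ldots,g_M$.

Linearization preserves values on Boolean points, so $g_M(0)$ is the truth value of $\Phi$. One linearization raises the total degree by at most one. A full pass makes the polynomial multilinear, and the following quantifier leaves degree at most $2\nu$. Since $\deg g_0\le3\nu$, every $g_i$ has degree at most $4\nu$.

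Each step has the form

$$
g_i(a)=E_i\bigl(a,\ g_{i-1}(a^{i,0}),\ g_{i-1}(a^{i,1})\bigr). \tag{1}
$$

Here $E_i$ is explicit, and $a^{i,b}$ is $a$ with the coordinate used at step $i$ replaced by $b$.

**The test.** A *claim at level $i$* is a pair $(a,c)\in\mathbb F^\nu\times\mathbb F$. It is true if $g_i(a)=c$. The test keeps a list of claims at each level. Initially the only claim is $(0,1)$, at level $M$. Each round adds at most one claim to each list, so no list exceeds $T$ claims.

Fix $2T$ distinct elements $e_{s,b}\in\mathbb F$, for $1\le s\le T$ and $b\in\{0,1\}$. In round $t$, do the following for every level $i\ge1$, using the lists as they stood at the start of the round.

- Let $(a_s,c_s)$ be the claims at level $i$. Interpolate the curve $\gamma_{t,i}:\mathbb F\to\mathbb F^\nu$ of degree below $2T$ with $\gamma_{t,i}(e_{s,b})=a_s^{i,b}$. For unused $s$, use the point $0$.
- Read from $\Pi_t$ a univariate polynomial $P_{t,i}$ of degree below $8\nu T$. Reject unless every claim in the list satisfies
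$$c_s=E_i\bigl(a_s,P_{t,i}(e_{s,0}),P_{t,i}(e_{s,1})\bigr).$$
- Append $(\gamma_{t,i}(r_t),P_{t,i}(r_t))$ to the list at level $i-1$.

After the last round, accept if all claims at level zero are true. This test runs in polynomial time. A message has $8\nu TM\lambda=O(T^2\log T)$ bits, because $\nu M\le T$.

**True formulas.** Use $P_{t,i}=g_{i-1}\circ\gamma_{t,i}$. These polynomials obey the degree bound and depend only on earlier challenges. By induction every claim is true, and (1) shows that every check passes.

**False formulas.** Let $\ell_t$ be the lowest level holding a false claim at the start of round $t$, and let $\ell_T$ be that level at the end. Then $\ell_1=M$. The sequence is nonincreasing because claims are never removed.

If $\ell_t\ge1$ and the polynomial

$$P_{t,\ell_t}-g_{\ell_t-1}\circ\gamma_{t,\ell_t} \tag{2}$$

is nonzero, let $L_t$ be its set of roots. Otherwise let $L_t$ be empty. In both cases $|L_t|\le8\nu T$.

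In an accepted transcript, $\ell_t\ge1$ throughout. A false claim at level $\ell_t$ passes its check in round $t$, so (1) implies that (2) is nonzero. If $r_t\notin L_t$, the claim appended at level $\ell_t-1$ is false, and $\ell_{t+1}<\ell_t$. This happens at most $M-1$ times. ∎

## 6 Containers that open when the formula is false

### 6.1 Storing the transcripts

**Definition 6.1 (Container).** Take the complete $T$-ary tree of height $h$, with leaves at height zero. Write $u0,\ldots,u(T-1)$ for the children of an internal node $u$.

Every non-root node of height $i$ has a table of $T^i$ slots. Each slot holds a flag and a *record*. A record for the node $v=us$ consists of

- a challenge $r_v\in\{0,1\}^\lambda$;
- a share $\sigma_v\in\{0,1\}^\lambda$;
- a share $\pi_{v,t}$, of the length of a message, for each $s<t\le T-1$.

The *address* of a challenge in this table is given by its first $i\log T$ bits. An assignment to all the tables is a *container*. It is *well formed* if the following conditions hold.

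- **(V1)** Every table has exactly one flagged slot, located at the address of the challenge stored in it. The record in that slot is called the record of the node.
- **(V2)** At every internal node $u$, the transcript given by
$$\Pi_t=\bigoplus_{s<t}\pi_{us,t},\qquad r_t=r_{ut}\qquad(1\le t<T)$$
is accepted.
- **(V3)** At every internal non-root node $u$, we have $\bigoplus_s\sigma_{us}=r_u$.

The *payload* of a well-formed container is the XOR of the shares $\sigma_v$ over the children $v$ of the root. We also call it the challenge of the root.

Each height below $h$ contributes $N$ slots. A container thus has $hN$ slots, each of $O(T^4)$ bits. Well-formedness and the payload are computable in polynomial time.

### 6.2 Opening a container

**Lemma 6.2.** If $\Phi$ is false, a deterministic algorithm makes $O(T^7)$ bit queries on every container and returns the payload whenever the container is well formed.

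*Proof.* We define a procedure $\mathrm{Open}(u)$ for each internal node $u$. It finds the records of $u0,u1,\ldots$ in order and returns the XOR of their shares $\sigma$.

For $t\ge1$, the records already found determine the transcript through $\Pi_t$, and hence the list $L_t$. The procedure probes the table of $ut$ at the address of each member of $L_t$. If it finds a flag, it takes that record.

Otherwise, and also when $t=0$, it uses a fallback. If $ut$ is a leaf, it reads the only slot of its table. If $ut$ is internal, it calls $\mathrm{Open}(ut)$ and probes the address of the returned challenge. The whole algorithm stops with output zero if a fallback finds no flag, or if one invocation would need more than $M$ fallbacks.

Suppose that the container is well formed. By (V1), any flagged slot holds the correct record. By (V3) and induction on height, every fallback succeeds. By (V2) and Theorem 5.1, each invocation needs at most $M$ fallbacks, including the one for $t=0$. Hence opening the root returns the payload.

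On every input, the number $c_i$ of probes used at height $i$ satisfies

$$c_0=0,\qquad c_i\le8\nu T^2+M(c_{i-1}+1).$$

Thus $c_h=O(T^2M^h)=O(T^3)$. Each probe costs $O(T^4)$ bit queries. ∎

### 6.3 Hiding the payload

Suppose now that $\Phi$ is true. Define a distribution $\mathcal V$ as follows. Choose the challenges of all nodes, including the root, independently and uniformly. At every internal node $u$, choose the shares uniformly subject to

$$
\bigoplus_s\sigma_{us}=r_u,\qquad
\bigoplus_{s<t}\pi_{us,t}=\Pi_t^*(r_{u1},\ldots,r_{u(t-1)})\quad(1\le t<T). \tag{3}
$$

Flag and store each record at its address, and fill all other slots with zeros. By Theorem 5.1, the result is always well formed. Let $\mathcal V_p$ be $\mathcal V$ conditioned on payload $p$.

A set $W$ of non-root nodes *exposes* an internal node if it contains all children of that node. Leaves are never exposed.

**Lemma 6.3.** Conditional on all challenges, the joint distribution of the records of $W$ depends only on the challenges of nodes that belong to $W$ or are exposed by $W$.

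*Proof.* The equations in (3) involve disjoint sets of shares, and these sets are sampled independently. If $W$ misses a holder of a share in one equation, the shares of that equation held in $W$ are independent and uniform.

Otherwise, their distribution depends only on the right side of the equation. For the first type of equation, this is the challenge of an exposed node. For the second type, it is a function of $r_{u1},\ldots,r_{u(t-1)}$, whose nodes are share holders and so belong to $W$. The only other data in the records are their own challenges. ∎

**Lemma 6.4.** If $\Phi$ is true, the acceptance probabilities of a classical algorithm making at most $q$ probes differ by at most $4q/N$ under any two distributions $\mathcal V_p$ and $\mathcal V_{p'}$.

*Proof.* We may assume that the algorithm is deterministic. Call a node *found* once its flagged slot has been probed, and let $W$ be the current set of found nodes.

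Conditional on all challenges, the probability of a given history is a product of two terms. The first indicates whether the hits and misses agree with the addresses. The second is the probability that the records of $W$ have their observed values. Lemma 6.3 therefore has two consequences.

First, a history that does not expose the root has the same probability for every payload. It is enough to bound the probability of exposing the root under $\mathcal V_p$.

Second, if a non-root node is neither found nor exposed, its challenge affects the probability of the history only through the misses in its table. Its address is then conditionally uniform among the unprobed slots. Declare the probes to such nodes blind.

At height $i$, let $q_i$ count probes, let $F_i$ count found nodes, and let $B_i$ count nodes found by blind probes. A node found by a non-blind probe has $T$ found children. Hence

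$$F_0=B_0,\qquad F_i\le B_i+F_{i-1}/T.$$

Lemma 4.1 gives $\mathbb E B_i\le4\,\mathbb E q_i/T^i$. The root is exposed exactly when $F_{h-1}=T$. Therefore

$$
\Pr[\text{root exposed}]\le\frac{\mathbb E F_{h-1}}T
\le\sum_{i<h}T^{i-h}\,\mathbb E B_i\le\frac{4q}N. \qquad ∎
$$

*Proof of Theorem 1.2.* Let $G$ map each well-formed container to the first bit of its payload. Its input length satisfies $N\le n=O(NT^4)$.

If $\Phi$ is false, Lemma 6.2 gives $\mathrm D(G)=O(T^7)=O(n^{7/h})$. If $\Phi$ is true, apply Lemma 6.4 to two payloads with different first bits. This gives $\mathrm R(G)\ge N/12=\Omega(n^{1-4/h})$. Since $h>7/\varepsilon$ and $\nu$ is large, both claimed bounds follow. ∎

## 7 From containers to a total function

### 7.1 The directory

**Definition 7.1.** The input of $f$ consists of containers $y_1,\ldots,y_N$ and a *directory*.

The directory is indexed by a complete binary tree with leaves $1,\ldots,N$. A node of height $i$ has an array of $2^iN$ slots. Every slot has a flag. At an internal node, every slot also holds two pointers, one into the array of each child. The root array has $N^2$ slots, indexed by $\{0,1\}^\lambda$.

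For a root position $p$ and a leaf $j$, start at slot $p$ and follow the pointers toward $j$, ignoring flags on the way. Let $\operatorname{mark}(p,j)$ be the flag of the slot reached in the array of $j$.

An index $j$ *wins* if

- **(W1)** the container $y_j$ is well formed, with payload $p_j$;
- **(W2)** the array of leaf $j$ has no flagged slot;
- **(W3)** $\operatorname{mark}(p_j,j')=1$ for every $j'\ne j$.

Set $f=1$ if some index wins, and $f=0$ otherwise.

The function is total, and a circuit for it can be constructed in polynomial time. Its input length satisfies

$$N^2\le n=O(N^2T^4). \tag{4}$$

### 7.2 Algorithms for a false formula

**Proposition 7.2.** If $\Phi$ is false, then $\mathrm D(f)=O(NT^7)$ and $\mathrm Q(f)=O(\sqrt N\,T^8)$.

*Proof.* Let $\tilde p_j$ be the output of the algorithm of Lemma 6.2 on $y_j$. For $j<j'$, say that $j$ *beats* $j'$ if $\operatorname{mark}(\tilde p_j,j')=1$, and that $j'$ beats $j$ otherwise. This defines a tournament on every input, and one comparison costs $O(T^7)$ queries.

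A winner beats every larger index by (W1) and (W3). It beats every smaller index by (W2).

**Deterministic algorithm.** A knockout with $N-1$ comparisons leaves the only possible winner. Read its container and its leaf array, and follow its $N-1$ directory paths. The total cost is $O(NT^7)$.

**Quantum algorithm.** Maintain a list of pivots, initially empty, and let $A$ be the set of indices that beat all pivots. Use quantum search to choose a uniform member of $A$ as the next pivot. Stop when $A$ is empty or after $\log N+5$ pivots.

The expected size of $A$ falls by at least half at each step. Thus $A$ is empty at the end with probability at least $31/32$. A winner stays in $A$ until it is chosen, and choosing it empties $A$. So if a winner exists and $A$ is empty, the winner is the last pivot. This stage costs $\sqrt N\,T^7(\log N)^{O(1)}$ queries.

It remains to verify the last pivot $j$. Quantum search checks (W2), and (W3) with $\tilde p_j$ in place of $p_j$, using $\sqrt N(\log N)^{O(1)}$ queries.

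For (W1), consider an internal container node $u$ of height $i$. We can check (V1) for $u$ and its children, and then (V2) and (V3) at $u$, omitting conditions that do not apply to the root. This takes $O(T)$ searches in tables of at most $T^i$ slots and $O(T)$ slot reads. Search for a failing node among the $T^{h-i}$ nodes of height $i$, for each $i$. The cost is $\sqrt N\,T^5(\log N)^{O(1)}$.

The logarithmic factors allow all search errors together to be kept below $1/10$. Since $(\log N)^{O(1)}=O(T)$, the bound follows. ∎

### 7.3 The randomized lower bound

Suppose that $\Phi$ is true. We define a random input $X$, used in both lower bounds.

Draw the containers independently from $\mathcal V$. Independently choose a uniform position $a_w$ in the array of every directory node $w$, and flag that slot. If $w$ is internal, store there the positions chosen for its two children. Fill all other directory slots with zeros. Every leaf array has a flag, so $f(X)=0$.

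**Proposition 7.3.** If $\Phi$ is true, then $\mathrm R(f)>N^2/400$.

*Proof.* Fix a deterministic algorithm making at most $q\le N^2/400$ probes, and run it on $X$. Call a directory node found once its flagged slot has been probed.

The position $a_w$ affects only the array of $w$ and the flagged slot of its parent. Hence we may declare a probe to this array blind if neither $w$ nor its parent has been found. For the root, we require only that it has not been found.

Every found leaf has an ancestor, possibly itself, that was found by a blind probe. A node of height $i$ has $2^i$ leaves below it and $2^iN$ slots. By Lemma 4.1, the expected number of found leaves is at most $4q/N$.

Choose $J\in\{1,\ldots,N\}$ uniformly and independently of $X$. Let $\mathcal G$ be the event that the algorithm outputs zero, makes at most $N/100$ probes to container $J$, and does not probe position $a_J$ of leaf array $J$. The preceding bound and Markov's inequality give

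$$\Pr_X[\mathcal G]\ge\Pr_X[\text{output }0]-\frac{104q}{N^2}.$$

Obtain $X'$ by replacing container $J$ with a sample from $\mathcal V_{a_{\rm root}}$. Once $J$ and everything outside this container are fixed, $\mathcal G$ can be decided with at most $N/100$ probes to it. Lemma 6.4, averaged over the original payload, gives

$$\Pr_{X'}[\mathcal G]\ge\Pr_X[\mathcal G]-0.04.$$

Finally, obtain $X''$ from $X'$ by erasing the flag in leaf array $J$. Then $J$ wins, so $f(X'')=1$. On $\mathcal G$, the runs on $X'$ and $X''$ coincide. Consequently

$$\Pr_X[\text{output }0]-\Pr_{X''}[\text{output }0]\le0.26+0.04<\tfrac13.$$

By averaging, this also holds for randomized algorithms. A bounded-error algorithm for $f$ would make the difference at least $1/3$. ∎

### 7.4 The quantum lower bound

**Proposition 7.4.** If $\Phi$ is true, then $\mathrm Q(f)=\Omega(N)$.

*Proof.* Draw $X$ as above. Independently choose a uniform index $J$ and a uniform root-to-leaf path $P$ of the container tree. Obtain $Y$ in two steps.

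1. Resample container $J$ from $\mathcal V$, conditional on the records of all its nodes outside $P$.
2. Choose new positions for the directory nodes on the path to leaf $J$. At the root, use the new payload of container $J$. At the other nodes, use fresh uniform positions. Rebuild the directory with these positions, omitting the flag in leaf array $J$.

Then $J$ wins in $Y$, so $f(Y)=1$.

The nodes outside $P$ expose no node on $P$. By Lemma 6.3, the challenges on $P$, including the payload, are independent and uniform conditional on the records outside $P$. The old and new containers are independent samples from this conditional distribution. Each has distribution $\mathcal V$ and is independent of $P$. We obtain two facts.

- Given $X$, the pair $(J,P)$ is uniform. Given also this pair, the new positions on both paths are independent and uniform.
- The input $Y$ determines $J$. Given $Y$, the path $P$ is uniform. Given also $P$, the old positions on both paths are independent and uniform.

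Only slots on the two paths can change, and every unflagged slot is zero. The next table bounds the probability that a given slot differs between $X$ and $Y$. "Flagged" refers to the input on which we condition, and $i$ is the height of the node holding the slot.

| Slot | Given $X$, flagged | Given $X$, unflagged | Given $Y$, flagged | Given $Y$, unflagged |
|---|---|---|---|---|
| Directory | $2^i/N$ | $1/N^2$ | $1$ | $1/(2^iN)$ |
| Container | $T^i/N^2$ | $1/N^2$ | $T^i/N$ | $1/N$ |

Let $\mathcal E$ be the event that the old and new positions differ in every array on the directory path and in every table on $P$ with more than one slot. Given either $X$ or $Y$, its probability is at least $1-2/N-2/T\ge1/2$. Conditioning the pair on $\mathcal E$ therefore at most doubles each entry of the table.

Take a pair satisfying $\mathcal E$ and a slot on which it differs. If the slot belongs to a container leaf, the probability given $X$ is already at most $2/N^2$. Every other such slot is flagged in exactly one of the two inputs. The relevant product of table entries is then $1/N^2$ for the directory and $T^i/N^3\le1/N^2$ for a container.

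The adversary bound applies to the conditioned pair with $\eta=4/N^2$. ∎

### 7.5 Comparing the bounds

*Proof of Theorem 1.1.* By (4) and $N=T^h$, we have $T\le n^{1/(2h)}$. If $\Phi$ is false, Proposition 7.2 gives

$$\mathrm D(f)=O\bigl(n^{1/2+7/(2h)}\bigr),\qquad \mathrm Q(f)=O\bigl(n^{1/4+4/h}\bigr).$$

If $\Phi$ is true, Propositions 7.3 and 7.4 give

$$\mathrm R(f)=\Omega\bigl(n^{1-2/h}\bigr),\qquad \mathrm Q(f)=\Omega\bigl(n^{1/2-1/h}\bigr).$$

Since $h>7/\varepsilon$, taking $\nu$ large absorbs the constants. ∎

*Proof of Corollary 1.4.* We use the standard XOR substitution; compare [22]. Replace each variable of $f$ by the XOR of two new variables. The new function has a tree with at most $2^{2\mathrm D(f)}$ leaves.

Conversely, take a tree for it with $S$ leaves and no repeated queries on any path. Simulate this tree to compute $f$. When it first queries a member of a pair, choose the answer leading to the subtree with fewer leaves. When it queries the second member, read the variable of $f$ and answer consistently. Each real query is preceded by its own halving step, so $\mathrm D(f)\le\log S$. Now apply Theorem 1.1 with a smaller $\varepsilon$. ∎

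## 8 Upper bounds for estimation

We use the following theorem of Gutoski and Wu [13]. Consider a zero-sum game in which a polynomial-time quantum referee exchanges polynomially many messages with one player, then polynomially many with the other, and finally announces the winner. The optimal winning probability can be computed within any fixed additive error in polynomial space.

*Proof of Proposition 1.3.* Constant functions have depth zero, and every other function satisfies

$$\mathrm D(f)=1+\min_i\max_b\mathrm D(f|_{x_i=b}).$$

This recursion can be evaluated in polynomial space.

For $\mathrm Q$, let the referee receive and measure an input $x$ from the first player. The referee then answers $q$ quantum queries to $x$ from the second player, who wins by announcing $f(x)$. For $\mathrm R$, the referee also measures every query. The second player's optimal winning probability is the best worst-case success probability of a $q$-query algorithm.

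Estimate this probability within $0.01$, and output the least $q$ whose estimate is at least $0.7$. This $q$ is at least the query complexity. It is at most three times the query complexity, because a majority of three runs succeeds with probability at least $20/27$.

For the second part, let $\mathrm C(f)$ be the certificate complexity. The statement $\mathrm C(f)\le c$ says that for every $x$ there is a set of at most $c$ positions such that every input agreeing with $x$ there has value $f(x)$. This is a $\Pi_3^p$ statement, so the oracle lets us compute $\mathrm C(f)$.

The standard inequalities $\mathrm C\le\mathrm R_0\le\mathrm D\le\mathrm C^2$ (see [9]), together with $\mathrm D\le n$, give $\mathrm D\le\sqrt n\,\mathrm C$. Thus $\lfloor\sqrt n\,\mathrm C(f)\rfloor$ approximates both $\mathrm D(f)$ and $\mathrm R_0(f)$ within a factor $\sqrt n$. ∎

## 9 Remaining questions

For deterministic and zero-error query complexity of total functions, the threshold exponent is $1/2$ unless PSPACE = PH. We have not determined it for the two bounded-error measures.

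For $\mathrm R$, the upper-bound argument fails because certificate complexity can be much larger than randomized query complexity [7]. Is approximation within $n^{1/2+c}$ still PSPACE-hard for some $c>0$?

For $\mathrm Q$, quantum search speeds up both the search for a record and the search for a winner. Can these searches be replaced by tasks with smaller quantum speedups, so as to raise the exponent above $1/4$?
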